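\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\tO}{\widetilde O}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\ph}{ph}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\newcommand{\pf}{\noindent{\bf Proof.} }

\title{\bf Logarithmic Iteration Complexity of Randomly Initialized Alternating Minimization for Real and Complex Phase Retrieval}
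\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alternating minimization (AM) is the classical method for phase retrieval and for mixed linear regression. It is usually started at random and run on a single data set. For an $n$-dimensional signal, the known iteration bounds in this setting require more than $n^{3/2}$ measurements. We prove that $n\,\mathrm{polylog}(n)$ Gaussian measurements suffice, and we determine the leading term of the iteration count. In the real case, with polynomially many measurements, AM recovers the signal exactly after $(\frac12+o(1))\log_2 n$ iterations, and not earlier. In the complex case, it converges linearly after $\frac12\log_{3/2}n+O(\log\log n)$ iterations. AM can be written as a Lagrange-Newton method with a frozen selection of phases, and the proof reduces its Lagrangian equations to dimension $O(\log n)$. A stability estimate for the selection and a nonsingularity estimate for the trajectory then show that the bias caused by reusing the data is a small multiple of the current correlation with the signal.
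\end{abstract}

\section{Introduction}
The subject of this paper is the phase retrieval problem
\begin{equation}\label{PR}
\min_{z\in\F^n,\ y\in\F^m}\ \tfrac12\|Az-y\|^2,\quad\text{s.t.}\quad y\in\M:=\{y\in\F^m:|y|=b\},
\end{equation}
where $\F$ is $\R$ or $\C$, the matrix $A\in\F^{m\times n}$ has independent standard Gaussian entries, and $b=|Ax|$ lists the measured moduli of a fixed unknown signal $x\ne0$. This is the standard test model for algorithms in crystallography and diffraction imaging. Over $\R$ it also describes a symmetric mixture of two linear regressions. Its difficulty lies in the set $\M$, which is nonconvex and has a discontinuous projection. The oldest method for \eqref{PR} is alternating minimization (AM), also called the Gerchberg-Saxton or error reduction algorithm \cite{GS,Fienup}:
\begin{equation}\label{AM}
z^{t+1}=G(z^t):=A^\dagger\big(b\odot\ph(Az^t)\big).
\end{equation}

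Guarantees with nearly linear sample size have followed two lines. The first helps AM with a ``{\it warm start}'' or with ``{\it fresh samples}'' in each iteration. Both devices are used in \cite{NJS,YCS,GR}. Waldspurger \cite{Wald} needs only the warm start, while Zhang \cite{ZhangBatch} and Chandrasekher, Pananjady and Thrampoulidis \cite{CPT} need only sample splitting. The second line keeps the random start and the single data set, but studies a different algorithm. Chen, Chi, Fan and Ma \cite{CCFM} prove that gradient descent on a smooth quartic loss reaches a neighborhood of $x$ in $O(\log n)$ iterations when $m\ge n\,\mathrm{polylog}(m)$. They leave open whether AM has such fast global convergence. Randomly initialized message passing has recently been analyzed in \cite{CSX}. There are also landscape results for overparametrized versions of \eqref{PR} \cite{McRae}, which do not give iteration counts.

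Much less is known about \eqref{AM} itself. Over $\C$, Waldspurger \cite{Wald} obtains an $O(\log n)$ bound for $m\ge Cn^2$ and conjectures convergence from a random start for $m\ge Cn$. Zhang \cite{Zhang} lowers the requirement to $m/\log^3m\ge Cn^{3/2}\log^{1/2}n$. We know of no iteration bound below $n^{3/2}$. Over $\R$, where $G$ is piecewise constant and saddle avoidance theorems do not apply, we know of no convergence guarantee at all in that range. The exponent $3/2$ has a simple origin. Each measurement influences its own prediction by about $n/m$. If this bias is treated as an additive error, it must be smaller than the initial correlation $n^{-1/2}$.

AM resembles the Lagrange-Newton algorithm of Zhao, Xiu, Qi and Luo \cite{ZXQL} for sparse nonlinear programming. They freeze the selection made by a discontinuous projection, take a Newton step on the resulting Lagrangian equations, and prove convergence from the stability of the selection and the nonsingularity of a reduced system. Their argument works near a stationary point. We reduce the equations of AM along a moving trajectory far from the solution. The reduction is obtained by the conditioning technique of \cite{Bolt,BM}, which was first applied to AM in \cite{Zhang}.

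Our contributions are the following.
\begin{itemize}
\item[(i)] We show that the phases selected by AM are close to those of a Gaussian trajectory, and that their mean difference is smaller than the least singular value of that trajectory. This turns the additive bias into a relative one (Theorem \ref{growth}).
\item[(ii)] For $m\ge n\log^{C_0}n$, with $C_0$ an absolute constant, randomly initialized AM converges to the signal over both fields with probability $1-O(1/\log n)$. The time needed to become correlated with the signal is $\frac12\log_2n$ over $\R$ and $\frac12\log_{3/2}n$ over $\C$, up to $O(\log\log n)$ (Theorem \ref{main}).
\item[(iii)] Over $\R$ the algorithm terminates at $\pm x$, after $(\frac12+o(1))\log_2n$ iterations if $m$ is polynomial in $n$. The same holds for hard EM on a noiseless symmetric mixture of two regressions.
\end{itemize}

Section 2 presents the Lagrangian equations and the mean behavior of one step. Section 3 reduces the equations and proves the stability and nonsingularity estimates. Section 4 establishes global convergence, Section 5 gives the application, and Section 6 concludes.

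We use the following notation. The phase is $\ph(w)=w/|w|$, with $\ph(0)=1$. Phases, moduli and the product $\odot$ act entrywise. We often use
\begin{equation}\label{phase}
|\ph(w')-\ph(w)|\le2|w'-w|/|w|\qquad(w\neq0).
\end{equation}
A standard Gaussian $g\in\F$ is rotation invariant with $\E|g|^2=1$. We normalize $\|x\|=1$ and write $a:=Ax$, $c(z):=|x^*z|/\|z\|$ and $\dist(z,x):=\min_{|\theta|=1}\|z-\theta x\|$. On $\F^m$ we put $\langle v,w\rangle:=v^*w/m$, with norm $\|\cdot\|_m$, and $P_V$ is the orthogonal projector onto a subspace $V$. Set
\[
k:=\dim_\R\F,\qquad \kappa:=1+1/k,\qquad \ell:=\log n,\qquad \delta:=\sqrt{n/(m-n)},\qquad \varepsilon:=m^{-1/2}\le\delta/\sqrt n .
\]
The letter $C$ and the symbols $O(\cdot)$, $\asymp$ refer to absolute constants. We write $p\lesssim q$ for $p\le\ell^Cq$, and $\tO(q)$ for a quantity of norm $\lesssim q$. Throughout, $n$ is large and $m\ge n\ell^{C_0}$. The hidden exponents depend neither on $C_0$ nor on the iteration index. The constant $C_0$ is chosen last, so that each of the finitely many products $\ell^C\delta^{p}$ with $p>0$ that occur below tends to zero.

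\section{Lagrangian Equations and the Algorithm}
This section identifies AM as a Lagrange-Newton method and describes one step up to an error of order $\delta$.

\subsection{Lagrangian Equations}
Write \eqref{PR} as the minimization of $\frac12\|r\|^2$ subject to $y-Az-r=0$ and $y\in\M$. At a stationary point the multiplier of the equality constraint is $r$. The analogue of the Lagrangian stationarity in \cite{ZXQL}, with unit step, is then $A^*r=0$ and $y\in\Pi_\M(y-r)=\Pi_\M(Az)$, where $\Pi_\M$ is the projection onto $\M$.

\begin{definition}
A selection at $z$ is a vector $\chi\in\F^m$ with entries of modulus one such that $Az=\chi\odot|Az|$. Its Lagrangian equation is
\begin{equation}\label{Leq}
F(z,r;\chi):=\begin{bmatrix}A^*r\\ Az+r-b\odot\chi\end{bmatrix}=0 .
\end{equation}
\end{definition}

The points of $\Pi_\M(Az)$ are the vectors $b\odot\chi$, so stationarity means that \eqref{Leq} holds for some selection. For frozen $\chi$ the map $F$ is affine, and its Jacobian is nonsingular because $A$ almost surely has full column rank. One Newton step therefore gives $z=A^\dagger(b\odot\chi)$, which is \eqref{AM}.

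\medskip
\noindent{\bf Algorithm 1} (AM with a random start).

\noindent{\bf Step 0.} {\tt (Initialization)} Draw $z^0$ uniformly from a sphere centered at $0$, independently of $A$. Set $t=0$.

\noindent{\bf Step 1.} {\tt (Selection)} Put $\chi^t=\ph(Az^t)$.

\noindent{\bf Step 2.} {\tt (Newton Step)} Solve $F(z^{t+1},r^{t+1};\chi^t)=0$, increase $t$ by one and return to Step 1.
\medskip

The radius of the sphere does not affect $z^1,z^2,\dots$. We take it to be $\varphi_0:=(\E|g|)^2$, which is $2/\pi$ over $\R$ and $\pi/4$ over $\C$.

\subsection{The Mean Newton Step}
For fixed $z\ne0$, let $\bar G(z):=\frac1m\E\,A^*(b\odot\ph(Az))$. This map is studied in \cite{Wald,Zhang,CPT}. We derive the properties that we need.

\begin{lemma}\label{mean}
If $c=c(z)<1$, then $\bar G(z)=\lambda z+\mu(x^*z)x$ with real numbers $0\le\lambda\le k\mu$. For $c\le1/2$,
\begin{equation}\label{lammu}
\lambda\|z\|=\varphi_0+O(c^2),\qquad \mu\|z\|=\varphi_0/k+O(c^2).
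\end{equation}
Moreover $\varphi_0\le\|\bar G(z)\|\le1$ for all $z\neq0$, and $\dist(\bar G(z),x)\to0$ as $c(z)\to1$, uniformly in $n$.
\end{lemma}
\pf Let $g,g'$ be independent standard Gaussians, $g_c:=cg+\sqrt{1-c^2}g'$ and $\varphi(c):=\E|g||g_c|$. Then $\bar G$ is the gradient of the convex function $\Phi(z):=\E\,b_1|(Az)_1|=\|z\|\varphi(c(z))$. This gives the formula, with $\lambda\|z\|=\varphi-c\varphi'$ and $\mu\|z\|=\varphi'/c$.

The Hermite expansion of the even function $|\cdot|$ gives $\varphi(c)=\sum_{j\ge0}\varphi_jc^{2j}$ with $\varphi_j\ge0$ and $\sum_j\varphi_j=1$. Since $|\cdot|$ is radial,
\[
\varphi_1=\mathrm{Cov}(|g|,|g|^2)^2/\mathrm{Var}(|g|^2)=\varphi_0/(2k).
\]
This proves \eqref{lammu} and $\lambda\|z\|\le\varphi_0\le k\mu\|z\|$. Also $\lambda\ge0$, because $\Phi$ is convex and even in the component of $z$ orthogonal to $x$.

Euler's identity gives $\|\bar G(z)\|\ge\varphi(c)\ge\varphi_0$. Bessel's inequality gives $\|\bar G(z)\|\le1$ and $\dist(\bar G(z),x)^2\le\E\big||g|\ph(g_c)-g\big|^2$. The last quantity tends to zero as $c\to1$. \qed

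\begin{lemma}\label{uniform}
With probability at least $1-2/\ell$,
\[
\|A^*A/m-I\|\le C\delta\qquad\text{and}\qquad\sup_{z\ne0}\|G(z)-\bar G(z)\|\le\Delta:=C\ell\delta\log m .
\]
\end{lemma}
\pf The first bound fails with probability at most $Ce^{-n}$ \cite[Section 4.6]{Ver}. By Markov's inequality and symmetrization, it then suffices to prove
\[
\E\sup_z\|A^*(\epsilon\odot b\odot\ph(Az))\|\le Cm\delta\log m,
\]
where $\epsilon$ is a vector of independent random signs. Over $\C$, round each phase down to a $2m$-th root of unity. This changes the expectation by $O(1)$. Over $\R$ no rounding is needed. Given $A$, the rounded vector is determined by the signs of at most $m^2$ real linear functions of $z$, so it takes at most $m^{Cn}$ values $\chi$. For each $\chi$ and each $v$ in a $\frac12$-net of the unit sphere of size at most $5^{2n}$, the variable $\mathrm{Re}\,(Av)^*(\epsilon\odot b\odot\chi)$ is subgaussian with parameter $\|A\|\|b\|_\infty$. The expected maximum is at most $C\|A\|\|b\|_\infty\sqrt{n\log m}$. Finally, $\E\|A\|\|b\|_\infty\le C\sqrt{m\log m}$. \qed

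\medskip
These lemmas are useful once $c(z^t)$ exceeds $\Delta$. A random start has $c(z^0)\approx n^{-1/2}$, which is far smaller when $m$ is nearly linear. The next section prepares the analysis of the iterations in between.

\section{Reduced Equations and Nonsingularity}
In this section $m\le n^3$, the point $z^0$ is fixed, and $T:=\lceil2\ell\rceil$. Let $\cU$ be the range of $A$, and put
\[
u_t:=Az^t,\qquad y_t:=b\odot\ph(u_t),\qquad \beta_t:=\langle a,u_t\rangle,\qquad \bar\beta_t:=\max_{s\le t}|\beta_s| .
\]
The Lagrangian equations say that $u_{t+1}\in\cU$ and $y_t-u_{t+1}\in\cU^\perp$. Since $a\in\cU$, they give
\begin{equation}\label{beta}
\beta_{t+1}=\langle a,y_t\rangle .
\end{equation}

\subsection{Reduced Lagrangian Equations}
Write $z^0=\alpha_0x+\zeta_0x'$ with $\zeta_0\ge0$ and a unit vector $x'\perp x$. Set $g_0:=Ax'$ and $V_0:=\spn(a,g_0)$. Each Newton step reveals $P_\cU$ on only two further dimensions. The next lemma is a version of the construction in \cite{Zhang}. Unit vectors in $\F^m$ refer to $\|\cdot\|_m$.

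\begin{lemma}\label{expose}
On an enlarged probability space there are vectors $g_1,\dots,g_T$, positive numbers $\tau_0,\dots,\tau_{T-1}$, and orthonormal vectors $f_0,h_1,\dots,f_{T-1},h_T$ in $V_0^\perp$ with the following properties. The vectors $a,g_0,\dots,g_T$ are independent and standard Gaussian. With $V_{t+1}:=V_t+\spn(f_t,h_{t+1})$, for each $t<T$:
\begin{itemize}
\item[(i)] $y_t\in V_t+\F f_t$, $\langle f_t,y_t\rangle\ge0$ and $u_{t+1}\in V_{t+1}$;
\item[(ii)] $g_{t+1}$ is independent of $V_t+\F f_t$, and $h_{t+1}$ is its normalized projection onto $(V_t+\F f_t)^\perp$;
\item[(iii)] $h_{t+1}+\tau_tf_t\in\cU$ and $f_t-\tau_th_{t+1}\in\cU^\perp$;
\item[(iv)] $\tau_t^2$ is distributed as a ratio of independent chi-square variables with $k(n-2-t)$ and $k(m-n-t)$ degrees of freedom.
\end{itemize}
\end{lemma}
\pf Let $\mathcal F_t$ be generated by $a,g_0,\dots,g_t,\tau_0,\dots,\tau_{t-1}$. We maintain three properties. The space $V_t$ contains $u_t$ and is invariant under $P_\cU$. The objects $V_t$, $u_t$ and $P_\cU|_{V_t}$ are $\mathcal F_t$-measurable. Given $\mathcal F_t$, the space $\cU_t:=\cU\cap V_t^\perp$ is a uniformly distributed subspace of $V_t^\perp$ of dimension $n-2-t$. For $t=0$ these hold because the restriction of $A$ to $\{x,x'\}^\perp$ is independent of $a,g_0$.

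Choose an $\mathcal F_t$-measurable unit vector $f_t\perp V_t$ as in (i), and put $\rho:=\|P_\cU f_t\|_m^2$. Almost surely $0<\rho<1$, and
\[
P_\cU f_t=\rho f_t+\sqrt{\rho(1-\rho)}\,h_{t+1}
\]
defines a unit vector $h_{t+1}\perp V_t+\F f_t$. With $\tau_t^2:=\rho/(1-\rho)$ we obtain (iii) and (iv). Hence $V_{t+1}$ is invariant and contains $u_{t+1}=P_\cU y_t$.

The conditional law of $\cU_t$ is invariant under the $\F$-linear isometries that fix $V_t+\F f_t$ pointwise. They preserve $\rho$ and act transitively on the possible pairs $(h_{t+1},\cU_{t+1})$. Given $\mathcal F_t$ and $\rho$, this pair is therefore uniformly distributed. Multiply $h_{t+1}$ by an independent radius with the appropriate chi law, and add an independent standard Gaussian vector of $V_t+\F f_t$. The result $g_{t+1}$ is standard Gaussian and independent of $\mathcal F_t$, and the three properties hold at $t+1$. \qed

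\medskip
Put $\cH:=\spn(h_1,\dots,h_T)$, $\cG:=V_0\oplus\cH$ and $\cW:=\spn(f_0,\dots,f_{T-1})$. Define $S$ by $Sf_t=\tau_th_{t+1}$ and $S=0$ on $\cW^\perp$. Decompose along $V_T=\cG\oplus\cW$:
\[
u_t=v_t+q_t,\qquad y_t=p_t+w_t,\qquad v_t,p_t\in\cG,\quad q_t,w_t\in\cW .
\]
In particular $q_0=0$, and $w_0=\nu f_0$ with $\nu\ge0$. By (iii), $\cU\cap V_T=\{v+S^*v:v\in\cG\}$ and $\cU^\perp\cap V_T=\{w-Sw:w\in\cW\}$. The first $T$ Newton steps thus satisfy the {\it reduced Lagrangian equations}
\begin{equation}\label{red}
v_{t+1}=p_t+S(w_t-q_{t+1}),\qquad q_{t+1}=S^*v_{t+1}.
\end{equation}

We next describe a single coordinate of the iterates. Let $\omega=(\sa,\sg_0,\dots,\sg_T)$ be standard Gaussian in $\F^{T+2}$. The rows $\omega_1,\dots,\omega_m$ of the matrix $(a,g_0,\dots,g_T)$ are independent copies of $\omega$. For a function $Z$ of $\omega$, put $\wh Z:=(Z(\omega_i))_{i\le m}$ and $\|Z\|_2^2:=\E|Z|^2$. A {\it form} is an $\F$-linear function of $\omega$, and $\Lambda$ is the $L^2$-projection onto the forms.

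\begin{definition}
A model of length $t\le T$ consists of forms $X_0,\dots,X_t$ and scalars $\Gamma_{sj}$, $0\le j<s\le t$. It defines recursively
\[
U_s:=X_s+\sum_{j<s}\Gamma_{sj}Y_j,\qquad Y_s:=|\sa|\ph(U_s).
\]
We write $X_s=\alpha_s\sa+\zeta_s\sg_0+\xi_s$ with $\xi_s\in\spn(\sg_1,\dots,\sg_T)$.
\end{definition}

The terms $\Gamma_{sj}Y_j$ describe the influence of a measurement on its own prediction. They correspond to the Onsager terms in \cite{Bolt,BM}. Let $\cD$ consist of the coordinates of $\omega$, the functions $Y_s$ of all models, and the indicators of the sets $\{|X|\le1\}$ for all forms $X$. Note that $|\sa|\ph(X)\in\cD$ for every form $X$.

\begin{lemma}\label{good}
With probability at least $1-2/\ell$, all entries of $a,g_0,\dots,g_T$ have modulus at most $\ell$, and
\begin{equation}\label{ULLN}
|\tau_t-\delta|+\|h_{t+1}-g_{t+1}\|_m\lesssim\varepsilon\quad(t<T),\qquad
\sup_{Z,Z'\in\cD}\big|\langle\wh Z,\wh Z'\rangle-\E\,\overline ZZ'\big|\lesssim\varepsilon .
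\end{equation}
\end{lemma}
\pf The entry bound and the first estimate follow from Gaussian and chi-square tail bounds, Lemma \ref{expose}(ii),(iv), and $\delta/\sqrt n\le2\varepsilon$.

For the second estimate we use two known facts. First, consider a parametrized family of sets defined by an existential formula over the reals, with at most $N$ variables in total and at most $N$ polynomial conditions of bounded degree. Its VC dimension is at most $N^{C}$ \cite[Section 2]{GJ}. Second, consider a class of functions bounded by $M$ whose subgraphs have VC dimension $V$. The expected largest deviation of an average over $m$ independent samples from its mean is at most $CM\sqrt{V/m}$ \cite[Theorems 2.6.7 and 2.14.1]{VW}.

Apply these facts to the real and imaginary parts of $\overline ZZ'\mathbf 1_{\{\|\omega\|_\infty\le\ell\}}$. These functions are bounded by $\ell^2$ and form $O(T^2)$ families, each with $O(T^2)$ real parameters. With $|\sa|$, $|U_s|$ and $\ph(U_s)$ as quantified variables, each subgraph is described by $O(T)$ conditions of bounded degree. The expected supremum is thus $\lesssim\varepsilon$. The truncation changes the means by at most $e^{-\ell^2/5}\le\varepsilon$. Markov's inequality finishes the proof. \qed

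\medskip
From now until the end of Section 4.1 we work on the event of Lemma \ref{good}. Since \eqref{ULLN} is uniform, it applies to models that depend on the data. The symbol $\E$ then integrates over $\omega$ only, with the model held fixed.

On this event $\|y_t\|_m,\|u_t\|_m\le1.1$. For each form $X=\alpha\sa+\zeta\sg_0+\xi$,
\begin{equation}\label{forms}
\|\wh X\|_m=(1+\tO(\varepsilon))\|X\|_2,\qquad\|P_\cH\wh X\|_m=(1+\tO(\varepsilon))\|\xi\|_2,\qquad\|P_\cW\wh X\|_m\lesssim\varepsilon\|\xi\|_2 .
\end{equation}
For $Z\in\cD$, the vector $\wh Z-\wh{\Lambda Z}$ has inner products $\tO(\varepsilon)$ with the nearly orthonormal basis $a,g_0,h_1,\dots,h_T$ of $\cG$. Hence
\begin{equation}\label{linpart}
P_\cG\wh Z=\wh{\Lambda Z}+\tO(\varepsilon).
\end{equation}

\subsection{Stability of the Selection}
In the rest of Section 3 we assume $m\le n^{9/5}$, so that $\varepsilon\le\delta^{9/4}$. Set
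\[
\sigma:=\delta^{k/2},\qquad\eta:=\delta^{1.2}\sigma .
\]
Then $\varepsilon\le\eta$ and $\varepsilon\le\delta^{1/4}\sigma^2$. The following induction hypothesis contains no hidden logarithms, so such factors cannot accumulate from one iteration to the next.

\begin{definition}\label{regular}
The trajectory is regular up to time $t$ if there is a model of length $t$, with $X_0=\alpha_0\sa+\zeta_0\sg_0$, such that for all $s\le t$ we have $u_s=\wh U_s$ and
\begin{gather}
\|X_s-\varphi_0\sg_0\|_2\le\delta^{0.9},\qquad\|\xi_s-s\nu\delta\sg_1\|_2\le\delta^{1.2},\label{R1}\\
\sum_{j<s}|\Gamma_{sj}|\le\delta^{1.9},\qquad\Big|\sum_{j<s}\Gamma_{sj}-\gamma_s\Big|\le\delta^{2.2}\ \text{ for some real }\gamma_s\ge0.\label{R2}
\end{gather}
\end{definition}

For such a model $y_s=\wh Y_s$. We compare $Y_s$ with $Y_s^0:=|\sa|\ph(X_s)$ and put $D_s:=Y_s-Y_s^0$. Lemma \ref{mean}, applied in $\F^{T+2}$, gives real numbers $\lambda_s,\mu_s$ with
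\begin{equation}\label{stein}
\Lambda Y^0_s=\lambda_sX_s+\mu_s\alpha_s\sa,\qquad\lambda_s=1+O(\delta^{0.9}),\qquad\mu_s=1/k+O(\delta^{0.9}).
\end{equation}

\begin{lemma}\label{stable}
Let the trajectory be regular up to time $t<T$, and let $s\le t$. Then:
\begin{itemize}
\item[(i)] $\E|\ph(U_s)-\ph(X_s)|\lesssim\eta$. Moreover $\|D_s\|_2\lesssim\delta^{0.1}\sigma$, and $\E|D_s||N|^j\lesssim\eta$ for every unit form $N$ and $0\le j\le3$.
\item[(ii)] $p_s=\lambda_s\wh X_s+\mu_s\alpha_sa+\tO(\eta)$.
\item[(iii)] $\frac12\le\nu\le1$, $\ \|w_s-w_0\|_m\lesssim\delta^{0.45}$, $\ \|P_\cH p_s\|_m+\|P_\cH v_{s+1}\|_m\lesssim\delta$, and $\|q_{s+1}\|_m\lesssim\delta^2$.
\end{itemize}
\end{lemma}
\pf (i) We may restrict all expectations to the event that $|\sa|,|N|\le\ell$ and $|X_j-X_s|\le2\ell\delta^{0.9}$ for all $j\le s$. Its complement contributes less than any power of $1/n$. On this event $|U_j-X_j|\le\ell\delta^{1.9}$ for $j\le s$.

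Over $\R$, the two signs can differ only if $|X_s|\le\ell\delta^{1.9}$. This has probability $\lesssim\delta^{1.9}\le\eta$.

Over $\C$, inequality \eqref{phase} gives $|\ph(U_j)-\ph(X_s)|\lesssim\delta^{0.9}/|X_s|$ for $j<s$. By \eqref{R2},
\[
U_s=\big(X_s+\gamma_s|\sa|\ph(X_s)\big)+\tO\big(\delta^{2.2}+\delta^{2.8}/|X_s|\big).
\]
The first bracket has the phase of $X_s$ and modulus at least $|X_s|$. Using \eqref{phase} again, and the bounded planar density of $X_s$, we get
\[
\E|\ph(U_s)-\ph(X_s)|\lesssim\E\min\Big\{1,\frac{\delta^{2.2}}{|X_s|}+\frac{\delta^{2.8}}{|X_s|^2}\Big\}\lesssim\delta^{2.2}=\eta .
\]
In both cases it follows that $\E|D_s||N|^j\lesssim\eta$ and $\|D_s\|_2\lesssim\eta^{1/2}\le\delta^{0.1}\sigma$.

(ii) By (i), $\|\Lambda D_s\|_2\lesssim\eta$. Combine this with \eqref{linpart} and \eqref{stein}.

(iii) We have $\nu^2=\|y_0\|_m^2-\|p_0\|_m^2=1-\varphi_0^2+o(1)$, which gives the first claim. By (i) and \eqref{phase},
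\[
\|Y_s-Y_0\|_2^2\lesssim\eta+\E\min\{1,\delta^{0.9}/|X_0|\}\lesssim\delta^{0.9}.
\]
With \eqref{ULLN} this gives the second claim. By \eqref{R1}, $\|\xi_s\|_2\lesssim\delta$, so (ii) and \eqref{forms} bound $P_\cH p_s$. The remaining bounds follow from \eqref{red} and $\|S\|\le1.1\delta$. \qed

\subsection{Nonsingularity}
The selections at different times are discontinuous along different subspaces. This makes them quantitatively independent.

\begin{lemma}\label{indep}
If the trajectory is regular up to time $t<T$, then for all $d\in\F^{t+1}$,
\[
\Big\|\sum_{s\le t}d_sw_s\Big\|_m\gtrsim\sigma\max_s|d_s| .
\]
\end{lemma}
\pf Normalize $\max_s|d_s|=|d_j|=1$. Let $N:=X_j/\|X_j\|_2$. For a form $X$, let $X^\perp$ be its component orthogonal to $N$, which is independent of $N$.

We first show that $\|X_s^\perp\|_2\ge\delta/4$ for $s\ne j$. Consider the determinant of the $(\sg_0,\sg_1)$-coefficients of $X_j$ and $X_s$. It is unchanged when $X_s$ is replaced by $X_s^\perp$, so its modulus is at most $\|X_s^\perp\|_2$. By \eqref{R1} it equals $(s-j)\varphi_0\nu\delta+O(\delta^{1.2})$. Since $\varphi_0\nu>0.3$, the claim follows. Also $\|\sa^\perp\|_2=1-o(1)$ by \eqref{R1}.

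With $\rho:=\delta/\ell^4$, consider the event
\[
\Omega:=\big\{|N|\le\rho,\quad|\sa^\perp|\ge\tfrac12,\quad|X_s^\perp|\ge\delta/\ell^2\text{ for all }s\ne j\big\}.
\]
The last two conditions hold together with probability at least $0.6-CT/\ell^2$, independently of the first. So $\Pr(\Omega)\ge\rho^k/C\gtrsim\sigma^2$.

Let $\omega\mapsto\omega'$ be the reflection that changes the sign of $N$ and fixes all forms orthogonal to $N$. It preserves the law of $\omega$. On $\Omega$ it changes every form $X$ by at most $2\rho\|X\|_2$. It almost surely reverses $\ph(X_j)$, and by \eqref{phase} it changes each other $\ph(X_s)$ by at most $5/\ell^2$ on $\Omega$. Put $Z:=(I-\Lambda)\sum_sd_sY_s^0$. Since $\|\Lambda\sum_sd_sY^0_s\|_2\le T$, on $\Omega$ we have
\[
|Z(\omega)-Z(\omega')|\ge|\sa|\,(2-5T/\ell^2)-4T\rho\ge\tfrac12 .
\]
Therefore $2\|Z\|_2\ge\frac12\Pr(\Omega)^{1/2}\gtrsim\sigma$.

Replacing $Y_s^0$ by $Y_s$ changes $Z$ by $\tO(\delta^{0.1}\sigma)$ in $L^2$, by Lemma \ref{stable}(i). Finally, \eqref{ULLN} and \eqref{linpart} give
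\[
\Big\|\sum_sd_sw_s\Big\|_m^2=\Big\|(I-\Lambda)\sum_sd_sY_s\Big\|_2^2+\tO(\varepsilon),
\]
and $\varepsilon\le\delta^{1/4}\sigma^2$. \qed

\medskip
We can now show that regularity persists while the correlation is small.

\begin{theorem}\label{persist}
If $t<T$ and $\bar\beta_t\le\ell^4\delta$, then the trajectory is regular up to time $t+1$, and the model satisfies
\begin{equation}\label{alphabeta}
\alpha_s=\beta_s+\tO(\delta^{1.9}\bar\beta_t+\varepsilon),\qquad s\le t .
\end{equation}
\end{theorem}
\pf Since $\alpha_0=\beta_0+\tO(\varepsilon)=\tO(\delta)$ and $|\alpha_0|^2+\zeta_0^2=\varphi_0^2$, the trajectory is regular up to time $0$. By induction we may assume regularity up to time $t$. Take the inner product of $u_s=\wh X_s+\sum_j\Gamma_{sj}y_j$ with $a$. By \eqref{beta},
\[
\beta_s=\alpha_s+\tO(\varepsilon)+\sum_{j<s}\Gamma_{sj}\beta_{j+1}.
\]
This proves \eqref{alphabeta}. In particular $|\alpha_s|\lesssim\delta$ for $s\le t$.

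{\it Step 1: the component in $\cW$.} For $s\le t$, Lemma \ref{stable}(iii) gives
\[
S^*\wh X_s=q_s-\sum_{j<s}\Gamma_{sj}S^*p_j=q_s+\tO(\delta^{3.9}).
\]
On $\cW$ we have $S^*S=\delta^2I+\tO(\delta\varepsilon)$. Applying $S^*$ to \eqref{red} and using Lemma \ref{stable}(ii), we obtain
\[
(1+\delta^2)q_{s+1}=\lambda_sq_s+\delta^2w_s+\tO(\delta\eta).
\]
Products of at most $T$ of the factors $\lambda_s$ lie in $[0,2]$. Hence there are real numbers $\gamma'_s\in[0,2\delta^2]$ with
\begin{equation}\label{qexp}
q_{t+1}=\sum_{s\le t}\gamma'_sw_s+\tO(\delta\eta).
\end{equation}

{\it Step 2: extension of the model.} We have $w_s\in\spn(f_0,\dots,f_s)$, and $w_0,\dots,w_t$ are linearly independent by Lemma \ref{indep}. So $\langle f_s,y_s\rangle\ne0$ for $s\le t$, and $V_{t+1}$ is spanned by $a,g_0,\dots,g_{t+1},y_0,\dots,y_t$. We can therefore write
\[
u_{t+1}=\wh X_{t+1}+\sum_{s\le t}\Gamma_{t+1,s}y_s
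\]
for a form $X_{t+1}$ and scalars $\Gamma_{t+1,s}$. Let $M:=\max_s|\Gamma_{t+1,s}|$ and $d_s:=\Gamma_{t+1,s}-\gamma'_s$. Projecting onto $\cH$ and using \eqref{forms} and Lemma \ref{stable}(iii) gives $\|\xi_{t+1}\|_2\lesssim\delta(1+M)$. Projecting onto $\cW$ and using \eqref{qexp} then gives
\begin{equation}\label{dw}
\Big\|\sum_sd_sw_s\Big\|_m\lesssim\delta\eta+\varepsilon\delta(1+M)\lesssim\delta\eta(1+M).
\end{equation}
By Lemma \ref{indep}, $\max_s|d_s|\lesssim\delta^{2.2}(1+M)$. This forces $M\le1$. Hence $\max_s|d_s|\lesssim\delta^{2.2}$ and $\sum_s|\Gamma_{t+1,s}|\lesssim\delta^2$. Replacing each $w_s$ by $w_0$ in \eqref{dw} yields
\[
\nu\Big|\sum_sd_s\Big|\lesssim\delta\eta+\delta^{2.2}\delta^{0.45}\lesssim\delta^{2.65}.
\]
Thus \eqref{R2} holds at time $t+1$, with $\gamma_{t+1}=\sum_s\gamma'_s$.

{\it Step 3: the forms.} For $s\le t$ we now have $\wh X_{s+1}=v_{s+1}+\tO(\delta^{1.9})$. By Lemma \ref{stable}(iii), $S(w_s-q_{s+1})=\nu\delta g_1+\tO(\delta^{1.45})$. Equation \eqref{red} and Lemma \ref{stable}(ii) give
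\begin{equation}\label{Xrec}
X_{s+1}=\lambda_sX_s+\mu_s\alpha_s\sa+\nu\delta\sg_1+\tO(\delta^{1.45}).
\end{equation}
By \eqref{lammu} and $|\alpha_s|\lesssim\delta$, we have $\lambda_s\|X_s\|_2=\varphi_0+\tO(\delta^2)$. So \eqref{Xrec} gives $\|X_{s+1}\|_2=\varphi_0+\tO(\delta)$ for each $s\le t$ separately. As $\|X_0\|_2=\varphi_0$, it follows that $\lambda_s=1+\tO(\delta)$ for all $s\le t$. Therefore
\[
X_{s+1}-X_s=\tO(\delta),\qquad\xi_{s+1}-\xi_s=\nu\delta\sg_1+\tO(\delta^{1.45}).
\]
Summing over $s\le t$ proves \eqref{R1} at time $t+1$. \qed

\begin{theorem}\label{nonsing}
Let the trajectory be regular up to time $t<T$, and put $X_s^\circ:=X_s-\alpha_s\sa$. Then the covariance matrix $\Sigma$ of $(X^\circ_0,\dots,X^\circ_t)$ is nonsingular, and $\|\Sigma^{-1/2}\|\lesssim1/(\delta\sigma)$.
\end{theorem}
\pf Let $R$ be the matrix whose $t+1$ columns are $\wh X_0^\circ=\zeta_0g_0$ and $S(w_s-q_{s+1})$, $s<t$. The first column is orthogonal to the others, and $\|Sw\|_m\ge\frac\delta2\|w\|_m$ on $\cW$. Lemma \ref{indep} and the bound $\|q_{s+1}\|_m\lesssim\delta^2\le\delta\sigma$ therefore give $\|Rd\|_m\gtrsim\delta\sigma\|d\|$ for all $d$.

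On the other hand, \eqref{red} and \eqref{forms} give
\[
S(w_s-q_{s+1})=v_{s+1}-p_s=\wh X_{s+1}+\sum_{j\le s}\Gamma_{s+1,j}p_j-p_s+\tO(\varepsilon).
\]
By Lemma \ref{stable}(ii), the right side is, up to $\tO(\eta)$, a combination of $a,\wh X^\circ_0,\dots,\wh X^\circ_t$ with bounded coefficients. The left side is orthogonal to $a$ and $\langle a,\wh X^\circ_j\rangle=\tO(\varepsilon)$, so the coefficient of $a$ is $\tO(\eta)$.

Let $B$ be the matrix with columns $\wh X^\circ_0,\dots,\wh X^\circ_t$. We have shown that $R=BH+\tO(\eta)$ for a square matrix $H$ with $\|H\|\lesssim1$. Since $\eta=\delta^{0.2}\delta\sigma$,
\[
\|BHd\|_m\gtrsim\delta\sigma\|d\|\gtrsim\delta\sigma\|Hd\|\qquad\text{for all }d .
\]
Thus $H$ is invertible, and $\|Bd\|_m\gtrsim\delta\sigma\|d\|$ for all $d$. By \eqref{forms} this is the assertion. \qed

\section{Global Convergence}
In this section we first follow the correlation through the initial iterations, and then count the iterations of the whole run.

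\subsection{Growth of the Correlation}
The selection sees the sign of $\sa$ only through the forms $X_s$. Theorem \ref{nonsing} limits how much these forms reveal about that sign. Sign symmetry also underlies the random-sign sequences of \cite{CCFM}, which are compared path by path for a smooth iteration. Here we use it inside an expectation, where no continuity is needed.

\begin{theorem}\label{growth}
Let $m\le n^3$. On the event of Lemma \ref{good}, for every $t<T$ with $\bar\beta_t\le\ell^4\delta$,
\[
|\beta_{t+1}-\kappa\beta_t|\lesssim\delta^{1/5}\bar\beta_t+\varepsilon+n^{-8/15}.
\]
\end{theorem}
\pf Case I: $m\le n^{9/5}$. Take the model of Theorem \ref{persist}. By \eqref{beta}, \eqref{ULLN} and \eqref{stein},
\begin{equation}\label{split}
\beta_{t+1}=\E\,\overline\sa Y_t+\tO(\varepsilon)=(\kappa+O(\delta^{0.9}))\alpha_t+\E\,\overline\sa D_t+\tO(\varepsilon).
\end{equation}
Write $X=(X_0,\dots,X_t)^\top=\alpha\sa+X^\circ$, where $\alpha=(\alpha_0,\dots,\alpha_t)^\top$ and $X^\circ$ is independent of $\sa$. The joint density of $(\sa,X)$ is proportional to
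\[
\exp\Big(-\tfrac k2\big(|\sa|^2+(X-\alpha\sa)^*\Sigma^{-1}(X-\alpha\sa)\big)\Big).
\]
This is an even function of $\sa$ multiplied by $\exp(k\,\mathrm{Re}(\overline\sa Q))$, where $Q:=\alpha^*\Sigma^{-1}X$. By the definition of a model, $D_t$ is a function of $|\sa|$ and $X$. Pairing the points $(\sa,X)$ and $(-\sa,X)$ therefore gives
\[
\E\,\overline\sa D_t=\E\big[\overline\sa D_t\tanh\big(k\,\mathrm{Re}(\overline\sa Q)\big)\big].
\]
Let $\theta:=\|\Sigma^{-1/2}\alpha\|$. Then $Q=\theta^2\sa+\theta N$ for a unit form $N$. If $\theta\le1$, the hyperbolic tangent has modulus at most $k\theta|\sa|(|\sa|+|N|)$. If $\theta>1$, its modulus is at most $\theta$. Lemma \ref{stable}(i), Theorem \ref{nonsing} and \eqref{alphabeta} now yield
\[
|\E\,\overline\sa D_t|\lesssim\theta\eta\lesssim\frac{\eta}{\delta\sigma}(\bar\beta_t+\varepsilon)=\delta^{1/5}(\bar\beta_t+\varepsilon).
\]
Inserting this and \eqref{alphabeta} into \eqref{split} proves the claim.

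\noindent Case II: $m>n^{9/5}$. Here an additive estimate suffices. Put $\eta':=\delta^{4/3}+\varepsilon\le Cn^{-8/15}$. Expand $v_s$ in the basis $a,g_0,h_1,\dots,h_T$, and let $X_s$ be the form with the same coefficients. Then $\|\xi_s\|_2=\|P_\cH v_s\|_m$, and $\alpha_s=\beta_s+\tO(\varepsilon)=\tO(\delta)$ for $s\le t$. We show by induction that, for $s\le t$,
\begin{equation}\label{caseII}
\|\xi_s\|_2\le2s\delta,\qquad\big|\|X_s\|_2-\varphi_0\big|\le\delta^{0.9}.
\end{equation}
This is clear for $s=0$. If it holds at $s$, then \eqref{stein} is valid and
\[
\|u_s-\wh X_s\|_m\le\|q_s\|_m+\|v_s-\wh X_s\|_m\lesssim\delta^2 .
\]
Let $\rho:=\delta^{4/(3k)}$. By \eqref{ULLN}, the proportion of indices with $|X_s(\omega_i)|\le\rho$ is $\lesssim\eta'$. Consider the contribution of the other indices to $\frac1m\|\ph(u_s)-\ph(\wh X_s)\|_1$. Over $\R$ it is $\tO(\delta^4/\rho^2)$ by Chebyshev's inequality. Over $\C$ it is $\tO(\delta^2/\rho)$ by \eqref{phase}. The whole average is thus $\lesssim\eta'$.

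The entries of $a$ and the $g_j$ are bounded by $\ell$. So $y_s-\wh{Y^0_s}$ has inner products $\tO(\eta')$ with these vectors, and hence with the $h_j$. By \eqref{linpart},
\begin{equation}\label{pII}
p_s=\lambda_s\wh X_s+\mu_s\alpha_sa+\tO(\eta').
\end{equation}
Now \eqref{red} gives
\[
\|\xi_{s+1}\|_2\le\lambda_s\|\xi_s\|_2+1.5\delta+\tO(\eta')\le\|\xi_s\|_2+2\delta .
\]
Together with \eqref{lammu}, it also gives $\|X_{s+1}\|_2=\varphi_0+\tO(\delta)$. This proves \eqref{caseII}. Finally, \eqref{beta} and \eqref{pII} give $\beta_{t+1}=\langle a,p_t\rangle=\kappa\beta_t+\tO(\eta')$. \qed

\subsection{Iteration Complexity}
It remains to describe the behavior near the solution. Over $\C$ this is known. Over $\R$ the selection eventually coincides with that of the solution, as in \cite{ZXQL}, and the next Newton step is exact. Finite termination of this type is proved for a sparse variant in \cite{CLLY}.

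\begin{lemma}\label{local}
There are absolute constants $d_0,\varrho\in(0,1)$ such that, with probability at least $1-C/n$, the following holds for all $z$ with $d:=\dist(z,x)\le d_0$.
\begin{itemize}
\item[(i)] If $\F=\C$, then $\dist(G(z),x)\le\varrho d$.
\item[(ii)] If $\F=\R$, then $\dist(G(z),x)\le C(d^{1/2}+\delta^{3/4})d$. If moreover $d\le m^{-3}$, then $G(z)=\pm x$.
\end{itemize}
\end{lemma}
\pf Part (i) is the local contraction theorem of Waldspurger \cite[Theorem 3.1 of the arXiv version]{Wald}. It holds for $m\ge Cn$, with failure probability at most $Ce^{-m/C}$.

For (ii), let $A_J$ consist of the rows of $A$ indexed by $J$. With probability at least $1-C/n$ we have $\frac m2I\preceq A^\top A\preceq2mI$ and $\min_i|a_i|\ge m^{-2}$, and also, for all $J$ and all $\rho>0$,
\[
\|A_J\|^2\le C\big(n+|J|\log(em/|J|)\big),\qquad\#\{i:|a_i|\le\rho\}\le m(\rho+\delta).
\]
The last two bounds follow from a union bound for Gaussian matrix norms \cite[Section 4.4]{Ver} and from the Dvoretzky-Kiefer-Wolfowitz inequality.

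Replacing $x$ by $-x$ if necessary, assume $\|z-x\|=d$. Let $J$ be the set where $\ph(Az)$ and $\ph(a)$ differ. For $i\in J$ we have $|a_i|\le|(A(z-x))_i|$. Hence
\[
\|G(z)-x\|=2\|(A^\top A)^{-1}A_J^\top a_J\|\le4\|A_J\|^2d/m .
\]
If $d\le m^{-3}$, then $\|A(z-x)\|_\infty<m^{-2}$ and $J$ is empty. In general $|J|/m\le\rho+\delta+2d^2/\rho^2$. Take $\rho=d^{2/3}$ and use $p\log(e/p)\le Cp^{3/4}$ for $0<p\le1$. \qed

\medskip
We now come to the main result.

\begin{theorem}\label{main}
There are absolute constants $C_0,C>0$ and $\varrho\in(0,1)$ with the following property. Let $x\in\F^n$ be a unit vector, let $A\in\F^{m\times n}$ have independent standard Gaussian entries, and let $m\ge n\log^{C_0}n$. Let $\{z^t\}$ be generated by Algorithm 1, and put $t_*:=\min\{t:c(z^t)>1/\log n\}$. Then, with probability at least $1-C/\log n$:
\begin{itemize}
\item[(i)] $\big|t_*-\frac12\log_\kappa n\big|\le C\log\log n$, where $\kappa=2$ if $\F=\R$ and $\kappa=3/2$ if $\F=\C$.
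\item[(ii)] If $\F=\R$, then $z^t=\pm x$ for all
\[
t\ge\frac12\log_2n+C\Big(\log\log m+\frac{\log m}{\log(m/n)}\Big).
\]
\item[(iii)] If $\F=\C$, then $\dist(z^t,x)\le\varrho^{\,t-t_1}$ for all $t\ge t_1:=\lceil\frac12\log_{3/2}n+C\log\log n\rceil$.
\end{itemize}
\end{theorem}
\pf By enlarging $C$ we may assume that $n$ is large. Put $c_t:=c(z^t)$. With probability at least $1-C/\ell$,
\[
\frac1{\ell\sqrt n}\le c_0\le\frac\ell{\sqrt n}.
\]
Fix such a $z^0$. We work on the events of Lemmas \ref{uniform} and \ref{local}, and also on that of Lemma \ref{good} if $m\le n^3$. We have $\Delta\le\ell^{-2}$, so $\frac12\le\|z^t\|\le2$ for all $t$.

{\it Stage 1.} We find a time $t_0$ such that
\begin{equation}\label{t0}
c_{t_0}\asymp\kappa^{t_0}c_0,\qquad c_{t_0}\ge\ell\Delta,\qquad c_t\le1/\ell\quad(t\le t_0).
\end{equation}
If $m>n^3$, then $\Delta\le C\ell^2/n$, and $t_0=0$ works.

Let $m\le n^3$. Since $\varepsilon\le\delta/\sqrt n$, we have $|\beta_0|=\varphi_0c_0+\tO(\varepsilon)\asymp c_0$. Suppose that $t<T$ and $|\beta_t|=\bar\beta_t\le\ell^4\delta$. The error in Theorem \ref{growth} is then $\lesssim(\delta^{1/5}+n^{-1/30})|\beta_t|$. Hence
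\[
|\beta_{t+1}|=\kappa(1+O(1/\ell))|\beta_t|,
\]
and in particular $|\beta_{t+1}|=\bar\beta_{t+1}$. Since $\kappa^Tc_0\to\infty$, there is a first time $t_0\le T$ with $|\beta_{t_0}|>\ell^4\delta$, and $|\beta_{t_0}|\asymp\kappa^{t_0}c_0$. Now $\beta_t=x^*z^t+O(\delta)$ by Lemma \ref{uniform}, and $\ell\Delta\le C\ell^3\delta$. This gives \eqref{t0}.

{\it Stage 2.} If $\ell\Delta\le c_t\le1/\ell$, then Lemmas \ref{mean} and \ref{uniform} give
\[
c_{t+1}=\kappa c_t(1+O(c_t^2))+O(\Delta)=\kappa c_t(1+O(1/\ell)).
\]
This stage lasts $O(\ell)$ steps, so $\kappa^{t_*}c_0\asymp c_{t_*}\asymp1/\ell$. This proves (i).

{\it Stage 3.} Let $\vartheta_t:=\arcsin c_t$ be the angle between $z^t$ and $x^\perp$. Since $0\le\lambda\le k\mu$ in Lemma \ref{mean}, the map $\bar G$ multiplies the tangent of this angle by at least $\kappa$. Therefore
\[
\vartheta_{t+1}\ge\arctan(\kappa\tan\vartheta_t)-C\Delta\ge\vartheta_t+C^{-1}\min\{\vartheta_t,\tfrac\pi2-\vartheta_t\}-C\Delta .
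\]
We have $\vartheta_{t_*}>1/\ell$ and $\Delta\le\ell^{-2}$. So the angle enters any fixed neighborhood of $\pi/2$ within $O(\log\ell)$ further steps. By Lemmas \ref{mean} and \ref{uniform}, one more step brings $\dist(z^t,x)$ below any prescribed absolute constant.

{\it Stage 4.} Over $\C$, Lemma \ref{local}(i) now gives (iii). Over $\R$, Lemma \ref{local}(ii) maps a distance $d\ge\delta^{3/2}$ to at most $Cd^{3/2}$. The distance thus falls below $\delta^{3/2}$ within $O(\log\log m)$ steps. From then on each step multiplies it by at most $C\delta^{3/4}\le\delta^{1/2}$. After $O(\log m/\log(m/n))$ more steps it is below $m^{-3}$, and all later iterates equal $\pm x$. This proves (ii). \qed

\begin{remark}
If $m$ is polynomial in $n$, the correction term in (ii) is $O(\log n/\log\log n)$. Together with (i), this shows that the time of exact recovery over $\R$ is $(\frac12+o(1))\log_2n$.
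\end{remark}

\section{Application to Mixed Linear Regression}
We apply the real case to a symmetric mixture of two noiseless regressions. One observes a standard Gaussian matrix $A\in\R^{m\times n}$ and responses $o=\epsilon\odot Ax$ with unknown labels $\epsilon\in\{\pm1\}^m$. The hard EM algorithm assigns each observation to the better fitting of the regressors $\pm z^t$ and then refits by least squares:
\begin{equation}\label{EM}
\epsilon^t=\ph(o)\odot\ph(Az^t),\qquad z^{t+1}=\arg\min_z\|o-\epsilon^t\odot Az\|^2 .
\end{equation}
Its global analysis in \cite{CPT} uses fresh observations at each step. The next result needs only one data set.

\begin{proposition}
Let $m\ge n\log^{C_0}n$ be polynomial in $n$, and let $z^0$ be drawn as in Algorithm 1. With probability at least $1-C/\log n$, for every choice of the labels, iteration \eqref{EM} reaches $(z^t,\epsilon^t)=\pm(x,\epsilon)$ after $(\frac12+o(1))\log_2n$ steps.
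\end{proposition}
\pf We have $\epsilon^t\odot o=|Ax|\odot\ph(Az^t)$, so $z^{t+1}=G(z^t)$ whatever the labels are. Apply Theorem \ref{main}. Almost surely $Ax$ has no zero entry, and then $z^t=\pm x$ gives $\epsilon^t=\pm\epsilon$. \qed

\section{Conclusion}
We have proved that randomly initialized alternating minimization solves real and complex Gaussian phase retrieval in logarithmically many iterations, from one data set of nearly linear size. This answers the question of \cite{CCFM} for AM, and it identifies the leading constant of the iteration count.

Two questions are not settled here. First, we have not optimized $C_0$, and our proof does not reach the regime $m=O(n)$ of Waldspurger's conjecture. It uses the fact that the iterates move only a short distance during the first $O(\log n)$ steps, and this requires $m/n$ to grow. Second, the reduction in Lemma \ref{expose} relies on rotation invariance, so iteration bounds for masked Fourier measurements would need a different argument.

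\end{document}
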